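\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}[section]
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\SQ}{\mathsf{SQ}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\sssp}{\textsf{SSSP}}
\newcommand{\mst}{\textsf{MST}}
\newcommand{\congest}{\textsf{CONGEST}}
\newcommand{\tO}{\tilde O}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}\ }

\title{Universally Optimal Distributed Shortest Paths\\ up to an Additive $n^{o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a network $G$ with $n$ nodes and diameter $D$ can approximate weighted single-source shortest paths (\sssp) in the \congest{} model. On the worst networks the answer is $\tilde\Theta(\sqrt n+D)$ rounds. Garay, Kutten, and Peleg (FOCS 1993) asked for more: a single algorithm that is as fast as possible on \emph{every} network. Haeupler, Wajc, and Zuzic (STOC 2021) showed that every network needs $\tilde\Omega(\SQ(G))$ rounds, where $\SQ(G)$ is its shortcut quality. This bound can be matched if all nodes are given the topology. In the standard model, where the topology is unknown, the known shortcut construction for general networks takes $\poly(\SQ(G))\cdot n^{o(1)}$ rounds.

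Our main result is a randomized $(1+o(1))$-approximation algorithm for \sssp{} that takes $\tO(\SQ(G)+n^{1/\log\log n})$ rounds in the standard model. It is therefore optimal up to a polylogarithmic factor on every network with $\SQ(G)\ge n^{1/\log\log n}$. The same time bound holds for minimum spanning tree, exact minimum cut, and the construction of shortcuts. On the remaining networks we lose a factor $2^{O(\sqrt{\log n})}$, which is the best factor known even for expanders.

We also give a \emph{deterministic} $\SQ(G)\cdot n^{o(1)}$-round algorithm for minimum spanning tree. All results rest on two tools: a bounded-hop flow algorithm whose running time is near-linear in the hop bound, and a reduction from routing in any network to routing in expanders.
\end{abstract}

\section{Introduction}

Some tasks in a network can be finished by talking to nearby nodes. Others, such as computing distances or a minimum spanning tree (\mst), force information to cross the whole network. When links have bounded bandwidth, a global task can be slow for two reasons: the information has far to go, or too much of it must pass through the same place. A central goal of distributed graph algorithms is to determine how much time these two obstacles cost.

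In terms of the number of nodes $n$ and the diameter $D$, the cost of approximate shortest paths is known. Nanongkai \cite{Nan14} gave a $(1+o(1))$-approximation in $\tO(n^{1/2}D^{1/4}+D)$ rounds, and asked to close the gap to the $\tilde\Omega(\sqrt n+D)$ lower bound of \cite{DHK12}. The gap was closed in \cite{HKN16,BKKL17}. However, the lower bound comes from specially built networks, and many networks allow much faster algorithms.

Garay, Kutten, and Peleg \cite{GKP98} had already posed the sharper question. Which parameter of a network determines the complexity of a global problem, and is there a \emph{universally optimal} algorithm, one that attains this complexity on every network? Haeupler, Wajc, and Zuzic \cite{HWZ21} answered the first half: the parameter is the shortcut quality $\SQ(G)$. They answered the second half only for nodes that are given a map of the network. This paper removes the map, at the price of an additive $n^{o(1)}$ rounds.

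\subsection{The Model}

We use the synchronous \congest{} model. The network is a connected simple undirected graph $G=(V,E)$ with $n$ nodes and hop diameter $D$. In one round, a node can send $O(\log n)$ bits over each incident edge. Nodes have distinct $O(\log n)$-bit IDs, private random bits, and unlimited computing power. A node initially knows $n$, its neighbors, and the weights of its incident edges, which lie in $\{1,\dots,\poly(n)\}$. Weights do not affect communication.

The notation $\tO$ hides $\poly\log n$ factors. \emph{With high probability} (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$.

\subsection{Problems \& Definitions}

In $\alpha$-approximate \sssp, every node must output a number between its weighted distance from a given source and $\alpha$ times that distance.

\begin{definition}[Shortcut quality \cite{GH16,HWZ21}]
Let $P_1,P_2,\dots$ be disjoint node sets, each inducing a connected subgraph. A \emph{shortcut} assigns an edge set $H_i$ to each $P_i$. It has quality $c+d$ if every edge lies in at most $c$ sets $H_i$, and any two nodes of $P_i$ are within $d$ hops in $G[P_i]\cup H_i$. We write $\SQ(G)$ for the least $Q$ such that every such collection has a shortcut of quality at most $Q$.
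\end{definition}

We always have $D\le\SQ(G)=O(\sqrt n+D)$ \cite{GH16}. The next problem is the usual interface to shortcuts.

\begin{definition}[Aggregation]
We are given a subgraph $F$ of $G$, and every node knows its incident $F$-edges. Every node also holds an $O(\log n)$-bit value. It must learn the combination of all values in its component of $F$ under a given commutative and associative operation, such as sum or minimum.
\end{definition}

Most of our work concerns a more basic problem. The \emph{quality} of a family of walks is the larger of two numbers: the length of its longest walk, and the maximum number of times an edge is traversed in total.

\begin{definition}[Pairwise exchange]
The nodes hold at most $n^3$ \emph{tokens} in total. Each token has a key and a message of $O(\log n)$ bits. Every key that occurs belongs to exactly two tokens, which form a \emph{pair}. Each token must learn the message of its partner. We write $\OPT$ for the least quality of a family of paths that joins all pairs.
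\end{definition}

\subsection{Our Results}

Table~\ref{tab} compares our bounds with earlier ones. The main result is the following.

\begin{theorem}[\sssp{} on every network]\label{thm:main}
On any weighted network $G$, \sssp{} can be $(1+o(1))$-approximated w.h.p.\ in $\tO(\SQ(G)+n^{1/\log\log n})$ rounds. The same bound holds for exact \mst{} and exact minimum cut. The nodes need no knowledge of the topology or of $\SQ(G)$.
\end{theorem}

These problems need $\tilde\Omega(\SQ(G))$ rounds on every network $G$, even for an algorithm designed for $G$ alone \cite{HWZ21}. Thus Theorem~\ref{thm:main} is optimal up to a polylogarithmic factor on every network with $\SQ(G)\ge n^{1/\log\log n}$. This includes every network whose complexity is polynomial in $n$. The theorem follows from the case $\delta=1/\log\log n$ of a general trade-off.

\begin{theorem}[Aggregation and shortcuts]\label{thm:agg}
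For any $\delta\in[1/\sqrt{\log n},1]$, aggregation can be solved w.h.p.\ in $2^{O(1/\delta)}\cdot\tO(\SQ(G)+n^\delta)$ rounds. Within the same time we can construct, for any given collection of parts, a shortcut whose quality obeys the same bound.
\end{theorem}

We do \emph{not} obtain a polylogarithmic ratio when $\SQ(G)$ is very small. There, $\delta=1/\sqrt{\log n}$ gives $\SQ(G)\cdot2^{O(\sqrt{\log n})}$ rounds. This extends to all networks the best bound known for expanders \cite{GL18}. Observation~\ref{obs} shows that routing on expanders is the only remaining obstacle.

Behind Theorem~\ref{thm:agg} is a routing algorithm that competes with the best paths for each individual instance.

\begin{theorem}[Pairwise exchange]\label{thm:exch}
Let $T\le n^3$ and $\delta\in[1/\sqrt{\log n},1]$ be given. There is an algorithm that runs for $2^{O(1/\delta)}\cdot\tO(T+n^\delta)$ rounds and, if $\OPT\le T$, solves pairwise exchange w.h.p. It also joins the pairs by walks whose quality obeys the same bound.
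\end{theorem}

Finally, randomness can be avoided if we accept a multiplicative $n^{o(1)}$.

\begin{theorem}[Deterministic algorithms]\label{thm:det}
Aggregation and \mst{} can be solved deterministically in $\SQ(G)\cdot n^{o(1)}$ rounds on every network $G$.
\end{theorem}

\begin{table}
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Problem & Topology & References & Time\\
\hline
$(1+o(1))$-\sssp & unknown & \cite{Nan14} & $\tO(n^{1/2}D^{1/4}+D)$\\
 & unknown & \cite{BKKL17} & $\tO(\sqrt n+D)$\\
 & known & \cite{HWZ21,RGH22} & $\tilde\Theta(\SQ(G))$\\
 & unknown & \cite{HRG22,RGH22} & $\poly(\SQ(G))\cdot n^{o(1)}$\\
 & unknown & {\bf this paper} & $\tO(\SQ(G))+n^{o(1)}$\\
\hline
Deterministic \mst & unknown & \cite{KP98} & $\tO(\sqrt n+D)$\\
 & unknown expander & \cite{CS20} & $n^{o(1)}$\\
 & known & \cite{HPRSZ24} & $\tO(\SQ(G))$\\
 & unknown & {\bf this paper} & $\SQ(G)\cdot n^{o(1)}$\\
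\hline
\end{tabular}
\caption{Earlier bounds and ours. The lower bound $\tilde\Omega(\SQ(G))$ applies to every row.}\label{tab}
\end{table}

\subsection{Related Work}

\paragraph{Shortcuts} Ghaffari and Haeupler \cite{GH16} introduced shortcuts. Efficient constructions are known for special families, such as networks that exclude a minor \cite{GH21}. For a known topology, hop-constrained oblivious routing \cite{GHZ21} yields near-optimal shortcuts \cite{HWZ21}, and \cite{HPRSZ24} gives deterministic algorithms.

\paragraph{Unknown Topologies} The closest earlier work is by Haeupler, R\"acke, and Ghaffari \cite{HRG22}. Their hop-constrained expander decompositions give $\poly(\SQ(G))\cdot n^{o(1)}$ rounds, which is almost optimal when $\SQ(G)=n^{o(1)}$. A bound of $\SQ(G)\cdot n^{o(1)}$ is stated in \cite{ZGY22} on the basis of a manuscript of that work; to our knowledge, the published version supports only the weaker bound (see the discussion in \cite{GZ22}). Theorem~\ref{thm:main} improves on both bounds, since its multiplicative overhead is polylogarithmic.

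\paragraph{Reductions to Aggregation} Approximate \sssp{} \cite{ZGY22,RGH22} and exact minimum cut \cite{GZ22} reduce to polylogarithmically many aggregations. We use these reductions as black boxes.

\paragraph{Expanders} Routing on expanders takes $2^{O(\sqrt{\log n})}$ rounds \cite{GKS17,GL18}. Chang and Saranurak \cite{CS20} gave deterministic routing, as well as the expander decompositions that we use.

\paragraph{Bounded-Hop Flows} Haeupler, Hershkowitz, and Saranurak \cite{HHS23} compute near-optimal $h$-hop flows in $\tO(h^{17})$ rounds. We need a weaker guarantee, but in $\tO(h)$ rounds. We obtain it from Sherman's area-convex regularizer \cite{She17}, whose uses include streaming algorithms for matching and transshipment \cite{AJJST22}.

\section{Overview}

\subsection{Tool 1: Bounded-Hop Matching in Near-Linear Time (Details in Section~\ref{sec:tool1})}

Suppose that tokens are red or blue, and that a red token is content to reach \emph{any} blue token.

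\begin{claim}[See Theorem~\ref{thm:match} for a formal statement]
If $\mu$ disjoint red--blue pairs can be joined by paths of quality $T$, then in $\tO(T)$ rounds we can join $\Omega(\mu)$ such pairs by paths of quality $\tO(T)$.
\end{claim}

This is a flow problem with a single commodity. The flow has value $\mu$, but its total mass over all edges can be $\mu T$. We therefore need relative accuracy $1/T$, for which multiplicative weights would take about $T^2$ iterations. Sherman's regularizer brings this down to $\tO(T)$. We give a version in which each node only talks to its neighbors and sends $O(\log n)$ bits at a time.

\subsection{Tool 2: Gathering Pairs into Expanders (Details in Section~\ref{sec:tool2})}

We grow a virtual graph on the tokens, called the \emph{overlay}, whose edges are paths in $G$. We decompose the overlay into expanders, called \emph{clusters}. If most pairs are split between clusters, we color each cluster red or blue at random. The unknown optimal paths then witness a large red--blue matching. Tool~1 finds one, and we add it to the overlay.

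\begin{claim}[See Theorem~\ref{thm:gather} for a formal statement]
With constant probability, within $O(\log n)$ repetitions some decomposition keeps half of the pairs inside clusters.
\end{claim}

The proof uses the entropy potential of the cut-matching game of \cite{KKOV07}, a variant of the game of \cite{KRV09}. Tool~1 already controls the lengths of the paths, so ordinary expander decompositions suffice.

\subsection{Sketches of Algorithms}

\paragraph{Pairwise Exchange (details in Sections~\ref{sec:meet} and~\ref{sec:exch})} It remains to let partners meet inside a cluster. Standard expander routing would take $2^{O(\sqrt{\log n})}$ overlay rounds, each costing $\tO(T)$ real rounds. Instead, we choose a few random \emph{hubs} and hash every key to a hub. Messages reach their hub by fixing one base-$k$ digit of its number at a time, as in \cite{GKS17,GL18}. The links needed for the next digit are made by joining two existing links that agree in this digit, much as in the sieve of \cite{BKW03}. With $k\approx n^{\delta/2}$ there are only $O(1/\delta)$ digits. A hub carries about $k^2$ times more traffic than a token. But hubs are few and randomly placed, so a real edge sees load about $T+k^2$ and not $Tk^2$. This is why the loss is additive.

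\paragraph{\sssp{} (details in Sections~\ref{sec:agg} and~\ref{sec:together})} Tree contraction reduces aggregation to exchanges between the ends of disjoint paths. Such instances have $\OPT\le\SQ(G)+2$. Known reductions then give \sssp{} and minimum cut.

\paragraph{Deterministic Algorithms (details in Section~\ref{sec:det})} The flow in Tool~1 is computed deterministically. We show how to round it, and how to schedule the resulting paths, in $\tO(T)$ rounds without randomness. The clusters are handled by the deterministic algorithms of \cite{CS20}.

\section{Main Tools}

Every subroutine runs for a number of rounds that is fixed in advance. When we compute expectations, we assume that subroutines that are correct w.h.p.\ are always correct. Formally, we replace a faulty output by a correct one; w.h.p.\ this does not change the execution.

We use two forms of the Chernoff bound. First, a sum of independent variables in $[0,a]$ with mean at most $m$ is $O(m+a\log n)$ w.h.p. Second, let $\beta=\Theta(\log n)$ be a large enough integer. Then a binomial or Poisson variable with mean $m\ge\beta$ lies strictly between $m/2$ and $2m$ w.h.p.

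A \emph{route} is a walk in $G$ with an $O(\log n)$-bit name, such that each node on it knows the previous and next edge at each of its positions. Any message can record its walk as a route while it travels. In particular, routes can be concatenated by sending messages along them.

\begin{lemma}[Random delays \cite{LMR94}]\label{lem:delay}
Suppose that messages follow independent random walks of length at most $Q\le\poly(n)$, possibly generated on the way. If every edge is traversed at most $Q$ times in expectation, then all messages can be delivered in $O(Q\log n)$ rounds w.h.p. In particular, this holds for any fixed family of routes of quality $Q$.
\end{lemma}
\begin{proof}
Each message waits for a uniformly random number of phases in $\{0,\dots,Q-1\}$ and then moves one hop per phase. The number of messages on a given edge in a given phase is a sum of independent indicators with mean at most $1$. So phases of $O(\log n)$ rounds suffice w.h.p.
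\end{proof}

\subsection{Bounded-Hop Matching in Near-Linear Time}\label{sec:tool1}

Let node $v$ hold $a_v$ red and $b_v$ blue tokens, with at most $n^3$ tokens in total, and let $T\le n^3$. Let $\mu$ be the largest number of disjoint red--blue pairs that can be joined by paths of quality at most $T$.

\begin{theorem}[Main result of Section~\ref{sec:tool1}]\label{thm:match}
Given $T$, in $\tO(T)$ rounds we can compute a matching between red and blue tokens of expected size at least $\mu/8$. Every matched pair is joined by a route that is a simple path. W.h.p.\ these routes have quality $O(T+\log n)$.
\end{theorem}

\subsubsection{Computing a Fractional Flow}

We use three kinds of arcs $e$, each with a capacity $u_e$ and a profit $\pi_e$.
\begin{itemize}
\item Each edge of $G$ gives two opposite \emph{network arcs}, with $u_e=T$ and $\pi_e=-1/(2T)$.
\item If $a_v>0$, there is an \emph{entry arc} with head $v$ and no tail, with $u_e=a_v$ and $\pi_e=1$.
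\item If $b_v>0$, there is an \emph{exit arc} with tail $v$ and no head, with $u_e=b_v$ and $\pi_e=0$.
\end{itemize}
There are at most $2n^2$ arcs, and $1\le u_e\le n^3$. A \emph{flow} is any vector $f$ with $0\le f_e\le u_e$; we do not require conservation. Let $\Delta_v(f)$ be the inflow of $v$ minus its outflow, and let $d_v(f)$ be their sum. Define
\[
\val(f)=\sum_e\pi_ef_e-\sum_v|\Delta_v(f)|.
\]

\begin{lemma}[Key lemma for Tool 1]\label{lem:flow}
There is a deterministic $O(T\log^2n)$-round algorithm that computes a flow $\bar f$ such that $\val(\bar f)\ge\mu/4$ whenever $\mu\ge1$. The value $\bar f_e$ is known to the endpoints of $e$.
\end{lemma}

\begin{proof}
For $y\in[-1,1]^V$ put
\[
g_e(y)=\pi_e+y_{\mathrm{head}(e)}-y_{\mathrm{tail}(e)},\qquad
q_e(y)=\tfrac12\big(y_{\mathrm{head}(e)}^2+y_{\mathrm{tail}(e)}^2\big),
\]
where a missing endpoint contributes $0$. Let
\[
\mathcal L(f,y)=\sum_ef_eg_e(y)=\sum_e\pi_ef_e+\sum_vy_v\Delta_v(f).
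\]
Then $\val(f)=\min_y\mathcal L(f,y)$. We run an approximate proximal point method (cf.\ \cite{Nem04}) on $\mathcal L$, with a regularizer modeled on that of \cite{She17}.

\paragraph{One step} We start from $f_e=n^{-2}$ and $y=0$. Given the current pair $(f,y)$, define for $z\in[-1,1]^V$
\begin{align*}
F_e(z)&=\min\Big\{u_e,\ f_e\exp\Big(\frac{g_e(z)-q_e(z)+q_e(y)}{32}\Big)\Big\},\\
W_v(z)&=\frac{d_v(f)\,y_v-\Delta_v(F(z))}{d_v(F(z))},
\end{align*}
and let $Y_v(z)$ be the point of $[-1,1]$ closest to $W_v(z)$. Put $\xi=n^{-5}/128$. A step finds $y'\in[-1,1]^V$ with $\|y'-Y(y')\|_\infty\le\xi$, and moves to $(f',y')$, where $f'=F(y')$.

\paragraph{A step takes $O(\log n)$ rounds} Since $|g_e|\le3$ and $0\le q_e\le1$, we have $F_e(z)\ge f_e/2$. Hence $|W_v(z)|\le3$. If $z$ changes by $\rho$ in the maximum norm, then $g_e$ and $q_e$ each change by at most $2\rho$. So $\ln F_e$ changes by at most $\rho/8$.

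Now view $W_v$ as a function of the numbers $\ln F_e$, on the convex region where $F_e\ge f_e/2$. Its partial derivatives are $-F_e(W_v\pm1)/d_v(F)$ for the arcs $e$ at $v$. Their absolute values sum to at most $4$. Therefore $Y$ is a contraction of $[-1,1]^V$ with factor $1/2$.

We iterate $Y$, starting from $y$ and rounding to multiples of $\xi/8$ each time. After $O(\log n)$ iterations we are within $\xi/2$ of the fixed point, which gives a valid $y'$. In an iteration, node $v$ only sends the $O(\log n)$-bit number $z_v$ to its neighbors. Both endpoints of $e$ compute $F_e(z)$ from these numbers, so flow values are never transmitted.

\paragraph{Progress} Let
\[
r(f,y)=\sum_ef_e\big(q_e(y)+32\ln f_e-32\big).
\]
The function $(s,t)\mapsto st^2/2+s\ln s$ is convex for $s\ge0$ and $|t|\le1$, because its Hessian has positive diagonal and determinant $1-t^2$. Each arc has at most two endpoints, so $r$ is convex. Hence
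\[
\mathcal D_x(x^*)=r(x^*)-r(x)-\langle\nabla r(x),x^*-x\rangle\ge0
\]
for every iterate $x$ and every pair $x^*=(f^*,y^*)$ of a flow and a point of $[-1,1]^V$.

Consider a step from $x=(f,y)$ to $x'=(f',y')$, and the vector
\[
h=\big(-g(y'),\Delta(f')\big)+\nabla r(x')-\nabla r(x).
\]
Its coordinate for an arc $e$ is
\[
h_e=-g_e(y')+q_e(y')-q_e(y)+32\ln(f'_e/f_e).
\]
This is zero unless $f'_e=u_e$, in which case it is at most zero. So $h_e(f'_e-f^*_e)\le0$.

Its coordinate for a node $v$ is $h_v=d_v(f')(y'_v-W_v)$, where $W_v$ and $Y_v$ are evaluated at $y'$. We have $(Y_v-W_v)(Y_v-y^*_v)\le0$, $|Y_v-W_v|\le2$, and $|y'_v-Y_v|\le\xi$. So $h_v(y'_v-y^*_v)\le4\xi d_v(f')$. Summing over all coordinates,
\[
\langle h,x'-x^*\rangle\le8\xi\|f'\|_1\le1/8.
\]
Direct expansion gives the two identities
\begin{align*}
\big\langle(-g(y'),\Delta(f')),x'-x^*\big\rangle&=\mathcal L(f^*,y')-\mathcal L(f',y^*),\\
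\langle\nabla r(x')-\nabla r(x),x'-x^*\rangle&=\mathcal D_{x'}(x^*)-\mathcal D_x(x^*)+\mathcal D_x(x').
\end{align*}
Since $\mathcal D_x(x')\ge0$, we conclude that
\begin{equation}\label{eq:step}
\mathcal L(f^*,y')-\mathcal L(f',y^*)\le\mathcal D_x(x^*)-\mathcal D_{x'}(x^*)+1/8.
\end{equation}

Let $f^*$ send one unit along each of the $\mu$ optimal paths, including its entry and exit arcs. This flow is conserved, so $\mathcal L(f^*,y')\ge\mu-\mu T/(2T)=\mu/2$ for all $y'$. Also $\|f^*\|_1\le3\mu T$. For the starting point $x_0$ and any $y^*$,
\[
\mathcal D_{x_0}(x^*)=\sum_e\Big(f^*_e\big(q_e(y^*)+32\ln(n^2f^*_e)-32\big)+32n^{-2}\Big)=O(\mu T\log n).
\]
Let $\bar f$ be the average of the flows produced by $I=\Theta(T\log n)$ steps, where $I$ is large enough that $\mathcal D_{x_0}(x^*)/I\le\mu/8$. Summing \eqref{eq:step} over the steps gives
\[
\mathcal L(\bar f,y^*)\ge\mu/2-\mu/8-1/8\ge\mu/4
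\]
for every $y^*$. Thus $\val(\bar f)\ge\mu/4$.
\end{proof}

\subsubsection{Turning the Flow into Routes (Proof of Theorem~\ref{thm:match})}

Let $m_v$ be the larger of the inflow and the outflow of $v$ in $\bar f$. Each red token at $v$ independently starts a walk with probability $\bar f_e/a_v$, where $e$ is the entry arc of $v$. A walk at $v$ takes each outgoing arc $e$ with probability $\bar f_e/m_v$, and dies with the remaining probability. It \emph{succeeds} if it takes an exit arc. We abandon it once it has used $2T$ network arcs.

By induction on the number of steps, every arc $e$ is used at most $\bar f_e$ times in expectation. Indeed, if this holds for the arcs entering $v$, then $v$ is visited at most $m_v$ times in expectation. Consequently, at most $|\Delta_v(\bar f)|$ walks die at $v$ in expectation. The expected number of abandoned walks is at most the total flow on network arcs divided by $2T$. Hence the expected number of successful walks is at least $\val(\bar f)\ge\mu/4$.

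Let $X$ walks succeed at $v$. Node $v$ matches $\min\{X,b_v\}$ of them to distinct blue tokens. Here $X$ is a sum of independent indicators with mean $m\le b_v$. For integers $X\ge0$ we have $\max\{X-b_v,0\}\le X(X-1)/(2b_v)$. So the expected loss at $v$ is at most $m^2/(2b_v)\le m/2$. The matching thus has expected size at least $\mu/8$.

By Lemma~\ref{lem:delay}, the walks take $O(T\log n)$ rounds. W.h.p.\ each edge lies on $O(T+\log n)$ distinct walks. Every node remembers the arc by which each walk left it for the last time. Following these arcs from the start of a walk gives a simple path to its end. One more message in each direction records this path as a route and reports the outcome. \qed

\subsection{Gathering Pairs into Expanders}\label{sec:tool2}

The conductance of a graph is the minimum, over all cuts, of the number of crossing edges divided by the smaller of the degree sums of the two sides. An \emph{$(\epsilon,\phi)$-decomposition} deletes at most an $\epsilon$ fraction of the edges, so that every remaining component is a single vertex or has conductance at least $\phi$. We call these components \emph{clusters}.

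\begin{fact}[Chang and Saranurak {\cite[Theorems 1.5, 1.1, and 1.2]{CS20}}]\label{fact:cs}
The following hold in \congest{} on graphs with $\poly(n)$ vertices.
\begin{enumerate}
\item[(a)] An $(\epsilon,\phi)$-decomposition can be computed w.h.p., where both $1/\phi$ and the number of rounds are $\poly(1/\epsilon,\log n)$.
\item[(b)] One can be computed deterministically, where both quantities are $\poly(1/\epsilon)\cdot n^{o(1)}$.
\item[(c)] In a graph of conductance $\phi$, suppose that every vertex is the source and the destination of $O(1)$ messages, addressed by ID. They can be delivered deterministically in $\poly(1/\phi)\cdot n^{o(1)}$ rounds.
\end{enumerate}
\end{fact}

An \emph{overlay} is a simple graph on the tokens in which every edge comes with a route between the nodes holding its endpoints. If these routes have quality $\tO(T)$, then Lemma~\ref{lem:delay} simulates one round of the overlay in $\tO(T)$ rounds. When we apply Fact~\ref{fact:cs} to an overlay, we regard it as padded with isolated vertices to exactly $n^3$ vertices.

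Let $\tau=\lceil768\ln n\rceil$. Starting from the overlay with no edges, we repeat the following for $t=1,\dots,\tau$.
\begin{enumerate}
\item Compute an $(\epsilon,\phi)$-decomposition of the current overlay by Fact~\ref{fact:cs}(a), with $\epsilon=1/(128\tau^2)$.
\item Each cluster elects a leader, which colors the whole cluster red or blue by a fair coin.
\item Compute a red--blue matching $M_t$ by Theorem~\ref{thm:match}, and add its edges to the overlay.
\end{enumerate}
The overlay always has degree at most $\tau$, and its routes are simple paths of quality $\tO(T)$. Clusters have diameter $O(\phi^{-1}\log n)=\tO(1)$. So the whole procedure takes $\tO(T)$ rounds.

\begin{theorem}[Main result of Section~\ref{sec:tool2}]\label{thm:gather}
Suppose that $\OPT\le T$. With probability at least $1/2$, in one of the $\tau$ decompositions at least half of the pairs have both tokens in the same cluster.
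\end{theorem}

For the analysis, give each token $u$ a probability distribution $p_u$ on the tokens, initially concentrated on $u$. When a matching is added, replace $p_u$ and $p_v$ by their average for each of its edges $uv$. Let $\Phi=\sum_uH(p_u)$, where $H$ is entropy with natural logarithms. By concavity, $\Phi$ never decreases. If there are $K$ pairs, then $0\le\Phi\le2K\ln(2K)$.

\begin{lemma}[Entropy gain, after \cite{KKOV07}]\label{lem:entropy}
Suppose that a partition of the tokens is crossed by $X$ edges of $M_1,\dots,M_{t-1}$, counted with multiplicity, and by every edge of $M_t$. Then adding $M_t$ increases $\Phi$ by at least $|M_t|-2X$.
\end{lemma}
\begin{proof}
Let $\lambda_u$ be the mass that $p_u$ puts outside the part containing $u$. Averaging along an edge $uv$ inside a part preserves $\lambda_u+\lambda_v$. Averaging along a crossing edge increases it by at most $1$. So $\sum_u\lambda_u\le X$ just before $M_t$ is added.

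For $uv\in M_t$, the total variation distance $\theta$ between $p_u$ and $p_v$ is at least $1-\lambda_u-\lambda_v$. Let $p$ be their average. By Pinsker's inequality,
\[
2H(p)-H(p_u)-H(p_v)=\mathrm{KL}(p_u\|p)+\mathrm{KL}(p_v\|p)\ge\theta^2\ge2\theta-1\ge1-2\lambda_u-2\lambda_v.
\]
Summing over $M_t$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gather}]
Call a decomposition \emph{bad} if it splits more than $K/2$ pairs. Condition on the $t$-th decomposition being bad. Each split pair gets two different colors with probability $1/2$, and these pairs can be joined by paths of quality $T$. So $\mathbb E[\mu]\ge K/4$ and $\mathbb E|M_t|\ge K/32$.

The overlay has at most $\tau K$ edges, and each belongs to at most $\tau$ matchings. Hence $X\le\epsilon\tau^2K=K/128$. By Lemma~\ref{lem:entropy}, $\Phi$ grows by at least $K/64$ in expectation. If all $\tau$ decompositions are bad with probability $\gamma$, then $\gamma\tau K/64\le2K\ln(2K)\le6K\ln n$. Thus $\gamma\le1/2$.
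\end{proof}

\section{Algorithms on General Networks}

\subsection{Meeting Inside a Cluster}\label{sec:meet}

\begin{theorem}[Main result of Section~\ref{sec:meet}]\label{thm:meet}
Consider one of the overlays of Section~\ref{sec:tool2} with its decomposition, and let $\delta\in[1/\sqrt{\log n},1]$. In $2^{O(1/\delta)}\cdot\tO(T+n^\delta)$ rounds we can, w.h.p., join by a route every pair whose tokens lie in the same cluster. The quality of these routes obeys the same bound.
\end{theorem}

Let $Q=\tO(T)$ bound the quality of the overlay's routes. Let $k$ be the least power of two with $k\ge n^{\delta/2}$, and put
\[
L=\lceil\log_k n^3\rceil=O(1/\delta),\qquad B=4\beta\cdot16^L.
\]
All clusters work in parallel. We describe one cluster $S$ with $N\ge2$ tokens.

A \emph{mixing walk} makes $\ell$ steps. In each step it takes each incident edge of the cluster with probability $1/(2\tau)$, and otherwise stays put. This chain is symmetric and lazy, and its conductance is at least $\phi/(2\tau)$. By \cite{SJ89}, for some $\ell=O(\tau^2\phi^{-2}\log n)=\tO(1)$ it ends at each token of $S$ with probability $(1\pm n^{-c})/N$, where $c$ is as large a constant as we wish.

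Let $M$ be the largest power of $k$ that is at most $\max\{1,N/k\}$, and let $\sigma=N/M$. Then $\sigma<k^2$, and $\sigma\ge k$ if $M>1$.

\paragraph{Step 1: Addresses} Using a breadth-first tree of the cluster, we number the tokens $0,\dots,N-1$. The leader broadcasts $N$ and a $t$-wise independent hash function from keys to $\{0,\dots,M-1\}$, where $t=\Theta(\log n)$. This takes $\tO(1)$ overlay rounds. The hash value of a token's key is its \emph{address}.

\paragraph{Step 2: Hubs and spokes} For each $j<M$, token $j$ starts a mixing walk. Its endpoint hosts a virtual processor, \emph{hub} $j$. Every hub then starts a Poisson number of mixing walks, with mean $2B\sigma$. We record these walks as routes in $G$ and call them \emph{spokes}.

\begin{lemma}[Congestion of the spokes]\label{lem:spokes}
W.h.p.\ the spokes of all clusters together traverse each edge of $G$ at most $\Gamma=O(B\ell(Q+k^2\log n))$ times, and Step~2 takes $\tO(\Gamma)$ rounds.
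\end{lemma}
\begin{proof}
Fix an edge $e$ of $G$. Let $c_S$ be the number of edges of cluster $S$ whose routes contain $e$, so that $\sum_Sc_S\le Q$. Let $z_v$ be the expected number of times a mixing walk from token $v$ traverses $e$. The overlay's routes are simple, so a mixing walk traverses $e$ at most $\ell$ times.

If one walk starts from every token of $S$, then in each step each edge of $S$ is used at most once in expectation. Hence $\sum_{v\in S}z_v\le\ell c_S$. In particular, Lemma~\ref{lem:delay} places the hubs in $\tO(\ell Q)$ rounds.

Let $Z$ be the sum, over all hubs of all clusters, of $4B\sigma z_v$, where $v$ hosts the hub. The terms are independent, and each is at most $4Bk^2\ell$. A hub lands on a given token with probability at most $2/N$. With $M$, $N$, and $\sigma$ depending on $S$, we get
\[
\mathbb E[Z]\le\sum_SM\cdot4B\sigma\cdot\frac2N\cdot\ell c_S\le8B\ell Q.
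\]
So $Z=O(B\ell(Q+k^2\log n))$ w.h.p. Also, w.h.p.\ every hub starts at most $4B\sigma$ spokes. Given the hosts and these numbers, the spokes are independent, have length at most $\ell Q$, and traverse $e$ at most $Z$ times in expectation. The Chernoff bound and Lemma~\ref{lem:delay} finish the proof.
\end{proof}

A \emph{link} is a route from one hub, its \emph{tail}, to a possibly equal hub, its \emph{head}. The tail knows the number of the head. We write hub numbers and addresses with $\log_kM\le L$ digits in base $k$. A \emph{level-$i$ class} consists of all hubs that share given first $i$ digits. If $M>1$, put
\[
s=\lfloor\sigma/k\rfloor\ge1,\qquad w_i=s\beta\cdot16^{L-i}.
\]
Whenever links are selected or paired below, this is done uniformly at random among the eligible ones.

\paragraph{Step 3: The first links} Every token puts the spokes that ended at it in random order. Along the first spoke it sends a \emph{probe}, carrying its key, to the hub at the other end. It joins the next $B$ spokes in consecutive pairs, which gives $B/2$ links. If $M>1$, every hub keeps $kw_0$ of the links of which it is the tail. These are the level-$0$ links.

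\paragraph{Step 4: One digit at a time} For $i=0,\dots,\log_kM-1$, every hub does the following for every digit value $j$.
\begin{enumerate}
\item It selects $w_i/2$ of its level-$i$ links whose heads have digit $j$ in position $i+1$.
\item It reserves half of them for its probes whose addresses have digit $j$ in that position. Each such probe moves along a link of its own.
\item It joins the other half in pairs. A pair with heads $a$ and $b$ becomes a new link from $a$ to $b$.
\end{enumerate}
Afterwards every hub keeps $kw_{i+1}$ of the new links of which it is the tail. These are the level-$(i+1)$ links.

\begin{lemma}[No shortage of links]\label{lem:links}
W.h.p.\ all selections in Steps~3 and~4 are possible, and every probe ends at the hub whose number is its address.
\end{lemma}
\begin{proof}
The claim depends on the spokes only through their endpoints. We may take the endpoints to be exactly uniform, since this changes probabilities by at most $n^{-c+O(1)}$.

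We first bound the number of probes with addresses in a class $C$. The number $X$ of keys with addresses in $C$ has mean at most $m=\sigma|C|$. By $t$-wise independence, $\mathbb E\binom Xt\le m^t/t!$, so $\Pr[X\ge2m+t]\le2^{-t}$. Fix a hash function for which every class $C$ contains the addresses of at most $4\sigma|C|+2t$ probes.

We maintain the following invariant at level $i$, conditioned on everything revealed so far. Every hub has $kw_i$ links, whose heads are uniform in its level-$i$ class. Every probe is at a uniform hub of the level-$i$ class of its address. All these heads and positions are independent.

\emph{Level $0$.} The numbers of spokes between the various hubs and tokens are independent Poisson variables with mean $2B/M$. So w.h.p.\ every token receives more than $B$ spokes. Given how many each token receives, their hubs, listed in the random order, are independent and uniform. If $M=1$ we are done. Otherwise, reveal the tails of the $NB/2$ links. Each hub is the tail of $\sigma B/2$ of them in expectation, and so of at least $\sigma B/4\ge kw_0$ w.h.p. The invariant holds.

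\emph{From level $i$ to level $i+1$.} Reveal the positions of the probes, and digit $i+1$ of every head. A hub has $w_i\ge\beta$ links for digit $j$ in expectation, and so at least $w_i/2$ w.h.p.

Let $C$ be a level-$(i+1)$ class. Its parent class has $k|C|$ hubs. So a given hub of the parent holds, in expectation, at most
\[
\frac{4\sigma|C|+2t}{k|C|}\le8s+t
\]
probes with addresses in $C$. W.h.p.\ it holds $O(s+\log n)$ of them. This is at most $w_i/4$ when $\beta$ is large enough, because $w_i\ge16s\beta$.

The remaining digits of the heads are still independent and uniform, and each link is used once. So the new positions of the probes, and the tails and heads of the new links, are independent and uniform in their level-$(i+1)$ classes. Class $C$ receives $k|C|\cdot w_i/8$ new links. Reveal their tails. Each hub of $C$ gets $kw_i/8$ of them in expectation, and so at least $kw_i/16=kw_{i+1}$ w.h.p. This restores the invariant.

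At the last level every class is a single hub, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meet}]
The two probes of a pair inside a cluster reach the same hub, which concatenates their walks into a route. A level-$i$ link consists of $2^{i+1}$ spokes, so this route consists of at most $2^{L+2}$ spokes. No spoke is used twice among the links of one level, or among the walks of all probes.

Therefore every family of routes that we use has length at most $2^{L+2}\ell Q$ and traverses each edge at most $\Gamma$ times. Both numbers are $2^{O(1/\delta)}\cdot\tO(T+n^\delta)$. Steps~3 and~4 send messages along such families $O(L)$ times, and Lemma~\ref{lem:delay} gives the time bound.
\end{proof}

\subsection{Pairwise Exchange (Proof of Theorem~\ref{thm:exch})}\label{sec:exch}

We work in phases. A phase runs the procedure of Section~\ref{sec:tool2} on the tokens that have no route yet, and applies Theorem~\ref{thm:meet} to each of its $\tau$ decompositions. The remaining pairs still satisfy $\OPT\le T$. By Theorem~\ref{thm:gather}, each phase halves their number with probability at least $1/2$, whatever happened before. So $O(\log n)$ phases join all pairs w.h.p.

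Each pair keeps the first route it obtains and exchanges its messages along it. The time and the quality are $O(\log^2n)$ times those of Theorem~\ref{thm:meet}. \qed

\subsection{Reducing Aggregation to Pairwise Exchange}\label{sec:agg}

The link between shortcuts and pairs joined by disjoint paths is due to \cite{HWZ21}. We include a direct proof of the form we need, using tree contraction \cite{MR85}.

\begin{lemma}[Aggregation from exchange]\label{lem:agg}
Aggregation and \mst{} reduce deterministically to $\tO(1)$ ordinary rounds and $\tO(1)$ instances of pairwise exchange, each with $\OPT\le\SQ(G)+2$.
\end{lemma}
\begin{proof}
Suppose that pairs are joined by edge-disjoint paths whose sets of interior nodes are disjoint. We claim that $\OPT\le\SQ(G)+2$. Take a best shortcut for the nonempty interiors $P_i$. Join each pair by the first edge of its path, a shortest path in $G[P_i]\cup H_i$, and the last edge of its path. This adds at most $2$ to the dilation and to the congestion, which proves the claim.

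First let $F$ be a forest. We maintain a virtual forest, initially $F$. Its edges stand for edge-disjoint paths of $F$ with disjoint interiors. The ends of a virtual edge know each other's IDs and use these as a key. By the claim, one round of the virtual forest is an exchange instance with $\OPT\le\SQ(G)+2$.

In a contraction step, the nodes of virtual degree $1$ or $2$ compute a maximal independent set of the subgraph they induce. This subgraph has maximum degree two, so $O(\log^*n)$ virtual rounds suffice \cite{Lin92}. Every node in the set passes its value to one neighbor, which combines it with its own, and then leaves. If the leaving node had two neighbors, it introduces them, and its two paths merge into one. The paths remain disjoint as required.

A step removes at least a sixth of every tree with more than one node. After $O(\log n)$ steps each tree is a single node, which knows the aggregate. Running the steps backward distributes it.

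For a general $F$ we first build a spanning forest of $F$ by Bor\r{u}vka's algorithm. In each of $O(\log n)$ phases, every current tree computes its least ID and then its least outgoing $F$-edge by the procedure above, and adds that edge. Taking $F=G$ and ordering the edges by weight, with ties broken by IDs, gives the \mst.
\end{proof}

\subsection{Putting Everything Together (Proofs of Theorems~\ref{thm:agg} and~\ref{thm:main})}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:agg}]
We solve the instances of Lemma~\ref{lem:agg} by Theorem~\ref{thm:exch}, starting with $T=1$. After each attempt, we check over a breadth-first tree of $G$ whether every token has heard from its partner. If not, we double $T$ and try again. A check takes $O(D)=O(\SQ(G))$ rounds. W.h.p.\ the doubling stops once $T\ge\SQ(G)+2$, which gives the time bound.

To construct a shortcut, let $F$ be the union of the graphs $G[P_i]$. Let $H_i$ consist of the routes used while contracting the final spanning tree of $P_i$. Every node of $P_i$ is joined to the last surviving node by $O(\log n)$ of these routes, and all routes come from $\tO(1)$ exchange instances. So the quality is as claimed.
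\end{proof}

In a round of the \emph{Minor-Aggregation model} \cite{ZGY22}, a chosen set of edges is contracted. Every resulting component then computes an aggregate of values held by its nodes, and an aggregate of values supplied by its incident edges. Such a round amounts to $\tO(1)$ aggregations and $\tO(1)$ ordinary rounds.

\begin{fact}[Known reductions]\label{fact:ma}
W.h.p., \sssp{} can be $(1+\epsilon)$-approximated in $\poly(1/\epsilon,\log n)$ Minor-Aggregation rounds (\cite{RGH22}, with the randomized flow rounding of \cite{ZGY22}). W.h.p., an exact minimum cut can be computed in $\tO(1)$ such rounds \cite{GZ22}.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta=1/\log\log n$ in Theorem~\ref{thm:agg}, so that $2^{O(1/\delta)}=\poly\log n$. Then apply Fact~\ref{fact:ma} with $\epsilon=1/\log n$. The bound for \mst{} follows from Lemma~\ref{lem:agg} by the same doubling argument.
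\end{proof}

\section{Deterministic Algorithms}\label{sec:det}

We first derandomize Tool~1. Lemma~\ref{lem:flow} is already deterministic, so we must replace the random walks and the random delays. Both replacements use one subroutine.

\paragraph{Cutting trails into segments} Suppose that we have $\poly(n)$ \emph{items}, each a copy of an arc, and that each node pairs up some of the item ends that it holds. This arranges the items into open and closed trails. Let a parameter $H$ be given.

At level $0$ every item is a \emph{segment}. A \emph{joint} is a pairing between two different segments. It is \emph{active} if both segments have at most $H$ items. To pass to the next level, the segments compute a maximal matching of the active joints and merge along it. They form a graph of maximum degree two, so this takes $O(\log^*n)$ transmissions along the segments \cite{Lin92}.

A level removes at least a third of the active joints and creates none. After $O(\log n)$ levels, \emph{every segment has at most $2H$ items, and every joint touches a segment with more than $H$ items.}

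\subsection{Rounding the Flow}

We use the bit-by-bit rounding of Cohen \cite{Coh95}, with long trails cut short.

\begin{lemma}[Deterministic rounding]\label{lem:round}
Let $N\ge1$ be the number of colored tokens, and let $\kappa\ge1$ be given, with $\kappa=\tO(1)$. In $\tO(T)$ deterministic rounds, a flow $\bar f$ can be turned into an integral flow $f$. If $\val(\bar f)\ge0$, then $\val(f)\ge\val(\bar f)-N/\kappa$.
\end{lemma}
\begin{proof}
Round all values down to multiples of $2^{-J}$. For a suitable $J=O(\log n)$ this loses at most $1/(2\kappa)$. Then, for $\eta=2^{-J},\dots,1/2$, we turn multiples of $\eta$ into multiples of $2\eta$ as follows.

The items are the arcs whose values are odd multiples of $\eta$. Each node pairs up its incident items regardless of direction, leaving at most one unpaired. Cut the trails with $H=40J\kappa T$. An edge of $G$ carries at most two items, so this takes $\tO(H)$ rounds. Along each segment we push $\eta$ units in one of its two directions, raising forward arcs and lowering backward arcs. Capacities are integers, so the result is again a flow.

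A pairing inside a segment does not change $\Delta_v$, and a joint at $v$ changes it by at most $2\eta$. If $v$ has an unpaired item, then $\Delta_v$ is an odd multiple of $\eta$. So the effect of that item alone on $|\Delta_v|$ is linear. Apart from the joints, each segment thus changes $\val$ by an amount whose sign flips with the direction of the push. The segment computes this amount and picks a direction that makes it nonnegative.

There are at most $\|f\|_1/\eta$ items, and hence at most $2\|f\|_1/(\eta H)$ joints. So we lose at most $4\|f\|_1/H$. The entry and exit arcs carry at most $N$ units in total. As long as $\val(f)\ge-N$, the network arcs carry at most $4TN$ units, so $\|f\|_1\le5TN$. By induction, each of the $J$ stages loses at most $N/(2J\kappa)$.
\end{proof}

\subsection{Scheduling the Paths}

\begin{fact}[Rozho\v{n} and Ghaffari \cite{RG20}]\label{fact:rg}
Given $d$, the vertices of a network of size $\poly(n)$ can be partitioned deterministically, in $\poly(d,\log n)$ rounds, into groups with $O(\log n)$ colors. Groups of the same color are at distance more than $d$. Each group has a Steiner tree of depth $\poly(d,\log n)$, and each edge lies in $\poly(d,\log n)$ of these trees.
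\end{fact}

\begin{lemma}[Deterministic scheduling]\label{lem:sched}
Suppose that the trails are directed walks and that every edge carries at most $H\le\poly(n)$ items. In $\tO(H)$ deterministic rounds we can cut the trails into segments as above and compute a schedule for them. The schedule sends a message along every segment, in either direction, in $\tO(H)$ rounds.
\end{lemma}
\begin{proof}
We give each segment a delay smaller than $2H$. The \emph{slot} of an item is the delay of its segment plus its position in the segment. We require that fewer than $b=\Theta(\log n)$ items on any arc share a slot. Going through the slots in increasing or decreasing order then gives the schedule.

We compute such delays for every level. At level $0$ we number the items on each arc. Suppose that levels $0,\dots,i$ have delays. We can then form the segments of level $i+1$ and tell every item its segment and position. It remains to choose their delays.

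Build a virtual network on the nodes of $G$ and the segments of levels $0,\dots,i+1$. Each segment is simulated by its first node. It is adjacent to the one or two segments of the previous level from which it was formed. Each item is adjacent to the tail of its arc. A virtual edge either stays within one node or runs along a segment that already has a delay. So a virtual round costs $\tO(H)$ rounds.

Apply Fact~\ref{fact:rg} to this network with $d=2i+4$. Every node of $G$ is within virtual distance $i+2$ of the new segments that use its outgoing arcs. Hence these segments belong to at most one group of each color.

Give each group an independent random seed of $O(\log^2n)$ bits. The seed defines $b$-wise independent delays for the new segments in the group, uniform in $\{0,\dots,2^{\lceil\log H\rceil}-1\}$. For a fixed arc and slot, each segment contributes at most one item, and the expected total is at most $1$. So the total reaches $b$ with probability at most $1/b!$. The expected number $\Psi$ of overloaded pairs of an arc and a slot is therefore less than $1/2$.

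We fix the seeds by conditional expectations, as in \cite{GK18}, one color at a time and one bit at a time. A node of $G$ can compute the contribution of its outgoing arcs to $\Psi$ for both values of the next bit. This contribution depends on at most one group of the current color. The node hands the two numbers to one item whose new segment belongs to that group. They are summed up through the levels and then along the Steiner tree. The group picks the better bit and sends it back down to all its items.

Rounding the numbers to $O(\log n)$ bits increases $\Psi$ by less than $1/2$ in total. At the end $\Psi$ is an integer smaller than $1$, so nothing is overloaded. All this takes $\tO(1)$ virtual rounds per level.
\end{proof}

\subsection{Putting Everything Together (Proof of Theorem~\ref{thm:det})}

\paragraph{Tool 1} Apply Lemmas~\ref{lem:flow} and~\ref{lem:round} to get an integral flow $f$, and make $f_e$ copies of every arc $e$. Each node pairs as many incoming copies with outgoing copies as it can. Consider the walks that begin with an entry copy. At most $\sum_v|\Delta_v(f)|$ of them fail to end with an exit copy. The number that use at least $2T$ network arcs is at most the flow on network arcs divided by $2T$. So at least $\val(f)$ walks are complete and shorter than $2T$.

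Apply Lemma~\ref{lem:sched} with $H=2T$ to the network copies. Each short complete walk becomes a single segment, or stays within one node. We obtain a red--blue matching of size at least $\mu/4-N/\kappa$, together with a schedule of length $\tO(T)$.

\paragraph{Tool 2} We use Fact~\ref{fact:cs}(b) for the decompositions. Name each cluster by its leader, using $\nu=O(\log n)$ bits. For each bit position, color the clusters by that bit and run the deterministic Tool~1 with $\kappa=32\nu$. We count the $\nu$ matchings over a breadth-first tree of $G$ and add the largest one to the overlay.

If a decomposition splits more than $K/2$ pairs, then some bit separates at least $K/(2\nu)$ of them. So the matching that we add has size at least
\[
\frac K{8\nu}-\frac{2K}{32\nu}=\frac K{16\nu}.
\]
With $\epsilon=1/(64\nu\tau^2)$, Lemma~\ref{lem:entropy} shows that $\Phi$ grows by at least $K/(32\nu)$. Hence, for a suitable $\tau=O(\log^2n)$, one of the $\tau$ decompositions keeps half of the pairs together. An overlay round costs $\tO(T)$ rounds, using the stored schedules.

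\paragraph{Meeting inside a cluster} Number the tokens of a cluster consecutively, and use these numbers as IDs. Sort the records (key, message, number) by key with Batcher's sorting network \cite{Bat68}. Each of its $O(\log^2n)$ layers is one call to Fact~\ref{fact:cs}(c). The records of partners are now adjacent, so $O(1)$ further calls deliver their messages.

Thus $O(\log n)$ phases solve pairwise exchange in $(T+D)\cdot n^{o(1)}$ rounds whenever $\OPT\le T$. Lemma~\ref{lem:agg} and the doubling argument of Section~\ref{sec:together} complete the proof. \qed

\medskip
The sorting step can also replace Theorem~\ref{thm:meet} in the randomized algorithm. This gives the following.

\begin{observation}[Expanders are the only obstacle]\label{obs}
Suppose that any permutation can be routed w.h.p.\ in $\rho$ rounds on every network with at most $n^3$ consecutively numbered nodes, degree $O(\log n)$, and conductance $1/\poly\log n$. Then aggregation and the problems of Theorem~\ref{thm:main} can be solved in $\tO(\rho\cdot\SQ(G))$ rounds on every $n$-node network $G$.
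\end{observation}

\section{Open Problems}

By Observation~\ref{obs}, a positive answer to the first question would remove the additive term from Theorem~\ref{thm:main}.

\begin{problem}
Can a permutation be routed in polylogarithmic time on an unknown expander?
\end{problem}

Our deterministic bound has a multiplicative $n^{o(1)}$. It also does not cover \sssp, because the deterministic reduction of \cite{RGH22} needs Eulerian orientations in addition to aggregations.

\begin{problem}
Can \mst{} and approximate \sssp{} be solved deterministically in $\tO(\SQ(G))+n^{o(1)}$ rounds?
\end{problem}

Finally, we have only considered approximate distances in undirected networks.

\begin{problem}
Which parameter of a network determines the complexity of exact \sssp{} and of directed reachability on that network?
\end{problem}

\end{document}
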